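\documentclass[a4paper]{amsproc}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{ex}{Example}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Kb}{\overline K}
\newcommand{\Rb}{\overline R}
\newcommand{\kb}{\overline k}
\newcommand{\mb}{\overline{\mathfrak m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\trop}{trop}

\title{Semistable reduction for wild quotients of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

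\begin{abstract}
Let $A$ be an abelian variety over a complete discrete valuation field of mixed characteristic $(0,p)$ with perfect residue field. We prove that the Kummer variety of $A$ has a projective strictly semistable model over a finite extension, also for $p=2$, whatever the dimension and the reduction of $A$. The same holds for a resolution of the quotient of $A$ by any finite group with a normal Sylow subgroup of order $p$. As an application, after a single finite extension of the base, all twists of $A$ by an automorphism of order $p$ have projective regular models with strict normal crossings, however wild their ramification.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Notation and conventions}
Throughout, $R$ is a complete discrete valuation ring with uniformizer $\pi$. Its fraction field $K$ has characteristic $0$, and its residue field $k$ is perfect of characteristic $p>0$. The scheme $S=\Spec R$ carries the log structure of its closed point. To \textbf{enlarge} $K$ is to replace it by a finite extension.

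We write $\Kb$ for an algebraic closure of $K$, and $\Rb$, $\mb$, $\kb$ for its valuation ring, maximal ideal and residue field. Fix a primitive $p$-th root of unity $\zeta$, put $t:=\zeta-1$, and fix compatible powers $t^r$ for $r\in\Q$. The valuation is normalized by $v(t)=1$, so $v(p)=p-1$. Intervals are intervals of $\Q$. A \textbf{lattice} in a $\Kb$-vector space is a finitely generated $\Rb$-submodule which spans it.

The \textbf{residue class} of a $\kb$-point of an $R$-scheme is the set of $\Rb$-points reducing to it. For an ideal $I$, we regard $v(I):=\min_{a\in I}v(a)$ as a function on $\Rb$-points. The \textbf{fixed ideal} of an automorphism $\sigma$ is the ideal of its fixed subscheme. On a stable affine open it is generated by the elements $\sigma a-a$.

Log regular schemes are understood as in \cite{Ka2}, and are specified by their boundary divisor. A flat $R$-scheme of finite type is \textbf{strictly semistable} if it is regular and its special fiber is a reduced divisor with strict normal crossings.

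\section{Introduction}
The semistable reduction conjecture predicts that a smooth projective variety over $K$ has a semistable model after $K$ is enlarged. In general this is known only up to an alteration \cite{dJ}. For an abelian variety $A$ it was proved by K\"unnemann \cite{Ku}, using Mumford's construction.

Log geometry controls quotients of such a model by groups of order prime to $p$. In this way Bellardini and Smeets \cite{BS} constructed log smooth models of tamely ramified abelian varieties. By Kummer \'etale descent, Zhao \cite{Zh} extended tamely ramified strict 1-motives to k\'et log 1-motives, and he asked what can be done without tameness. On the side of models, the basic obstacle is the quotient by an automorphism of order $p$. We remove this obstacle over a finite extension of $K$, for every abelian variety.

\begin{thm}[See Subsection \ref{subsec4.2}]\label{thm1.1}
Let $A$ be an abelian variety over $K$. Let $G$ be a finite group acting faithfully on the variety $A$, not necessarily fixing the origin. Assume that $G$ has a normal subgroup of order $p$ and of index prime to $p$. After enlarging $K$, there are a projective strictly semistable $R$-scheme $\mc Y$ and a birational morphism $\mc Y_K\to A/G$, which is an isomorphism over the image of the locus where $G$ acts freely.
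\end{thm}

Thus the conjecture holds for $A/G$ when such a group acts freely. We can also prescribe the generic fiber for the Kummer variety $\Km(A)$, the quotient by $\pm1$ of the blow-up of $A$ along $A[2]$.

\begin{thm}[See Subsection \ref{subsec4.2}]\label{thm1.2}
For every $p$ and every abelian variety $A$ over $K$, the variety $\Km(A)$ has a projective strictly semistable model over a finite extension of $K$.
\end{thm}

A wildly ramified abelian variety has no proper log smooth model \cite{Na}. What one can hope for is a regular model with normal crossings. Let $\sigma$ be an automorphism of $A$ of order $p$, let $F$ be an extension of $K$, and let $L/F$ be cyclic of degree $p$ with a chosen generator of its Galois group. The \textbf{twist} $A^{L/F}$ is the quotient of $A\times_K\Spec L$ by the diagonal action of $\Z/p\Z$.

\begin{thm}[See Section \ref{sec5}]\label{thm1.3}
Let $\sigma$ be an automorphism of order $p$ of an abelian variety $A$ over $K$. There is a finite extension $K_0/K$ with the following property. For every extension $F/K_0$ of complete discrete valuation fields, and every cyclic extension $L/F$ of degree $p$, the twist $A^{L/F}$ has a projective regular model whose reduced special fiber has strict normal crossings.
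\end{thm}

The residue field of $F$ may be imperfect, and there is no bound on the conductor of $L/F$. The theorem covers the quadratic twists of any abelian variety when $p=2$. Applied to the cyclic shift of $A^p$, it covers the Weil restrictions $\mathrm{Res}_{L/F}A_L$.

We now compare with earlier work. For odd $p$, Theorem \ref{thm1.2} is a tame statement, and Overkamp \cite{Ov} describes the degenerations of Kummer surfaces in that case. For $p=2$, Lazda--Skorobogatov \cite{LS} and Matsumoto \cite{Ma} treat abelian surfaces with good reduction. Regular models of surfaces exist by Cossart--Piltant \cite{CP}. Over a field of characteristic $p$, Fan and Li \cite{FL} study linear $\Z/p\Z$-quotients by combining a weighted blow-up with the criterion of Kir\'aly and L\"utkebohmert \cite{KL}, and we use the same combination. Perry and Schreieder \cite{PS} sketch resolution of singularities over perfect fields of large characteristic, and they report an anonymous formal proof in every positive characteristic. Those statements concern varieties over a field, and we do not use them.

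Here is the idea of the proof. By \cite{KL}, the quotient by $\sigma$ is harmless once the fixed ideal is invertible. Principalizing the fixed ideal does not suffice, because the fixed ideal of a blow-up is in general larger than the pull-back of the old one. We therefore look in the formal group of $A$ for the largest open polydisc $E_r$ on which $\sigma$ is the identity modulo $t^r$. This condition refers to the integral structure of $E_r$ itself. The relation $\sigma^p=1$ turns it into a fixed point problem for a single lattice in the Lie algebra. Tameness of definable families of lattices then shows that $E_r$ changes shape only finitely often. Each shape dictates weighted blow-ups, and at $r=1$ the automorphism becomes part of an action of $\mu_p$.

We use the reduced fiber theorem for tubular neighborhoods, as do Abbes and Saito \cite{AS}. We present weighted blow-ups as schemes with torus action, following W{\l}odarczyk \cite{Wl}.

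Two questions are not settled here. The first is the case where $p^2$ divides $|G|$: after one quotient, the local group structure that we use is lost. The second is the existence of regular models for all wildly ramified abelian varieties. In particular we do not show that one can take $K_0=K$, since our centers need not be defined over $K$.

Section \ref{sec2} constructs the polydiscs $E_r$. Section \ref{sec3} uses them to make the fixed ideal invertible. Section \ref{sec4} proves Theorems \ref{thm1.1} and \ref{thm1.2}, and Section \ref{sec5} proves Theorem \ref{thm1.3}.

\section{Small polydiscs}\label{sec2}
In this section $B$ is a semi-abelian scheme of relative dimension $g$ over $R$, and $\sigma_0$ is a group automorphism of $B$ with $\sigma_0^p=1$. We put $f:=\sigma_0-1$, and denote its differential at the origin by $f'$.

Let $D$ be the kernel of $B(\Rb)\to B(\kb)$. We identify $D$ with $\mb^g$ by local equations $x=(x_1,\dots,x_g)$ of the zero section. The logarithm of the formal group is integral in degrees less than $p$. So we may choose $x$ such that, modulo terms of degree at least $p$, the group law is addition and every endomorphism of $B$ is linear.

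\subsection{Polydiscs in subgroups}
A \textbf{polydisc} is an admissible open subset $E\ni0$ of $D$ which is isomorphic, over a finite extension of $K$, to the open unit polydisc. \textbf{Coordinates} on $E$ are the components $y_1,\dots,y_g$ of such an isomorphism sending $0$ to $0$. A \textbf{pointed map} is an analytic map from an open unit polydisc of any dimension, defined over a finite extension of $K$, which sends $0$ to $0$.

For $r\ge0$ put
$$E(r):=\{b\in E: v(y_i(b))\ge r\text{ for all }i\},$$
and let $\ell(E)\subset\Kb^g$ be the lattice spanned by the tangent vectors $\partial/\partial y_i$ at $0$. Pointed maps between open unit polydiscs are given by integral power series. Hence $E(r)$ and $\ell(E)$ do not depend on the coordinates, and they increase with $E$. If $E\subset E'$ and $\ell(E)=\ell(E')$, then $E=E'$. If $E$ is a subgroup, so is $E(r)$.

The word \textbf{definable} refers to the algebraically closed valued field $\Kb$, with parameters. We use the following facts.
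\begin{enumerate}[(D1)]
\item Definable subsets of $\Q$ are finite unions of intervals and points, and definable functions on them with values in $\Q$ are piecewise affine. A definable function from the $\kb$-points of a variety to $\Q$ has finite image. See \cite[\S2.1]{HHM}.
\item A definable $\Rb$-submodule of $\Kb^n$ is, in a suitable basis, a direct sum of copies of $\Rb$, $\mb$ and $\Kb$ \cite[Lem. 2.2.4]{HHM}.
\item Given a definable family of lattices in $\Kb^n$ indexed by a subset of $\Q$, there are finitely many bases such that each member is diagonal in one of them \cite[Prop. 6.2.2]{HL}.
\end{enumerate}

Put $\phi:=(f,f^2,\dots,f^p):B\to B^p$.

\begin{lem}\label{lem2.1}
There are an affine open neighborhood $V$ of the zero section and a finite-dimensional space $W\subset\mc O(V_{\Kb})$ of functions vanishing at $0$, with the following property. Let $N\subset\mb^{gp}=D^p$ be a lattice such that $H:=\phi^{-1}(N)$ is a subgroup of $B(\Rb)$. Then $H\cap D$ contains a polydisc $E$ such that
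\begin{enumerate}[(1)]
\item $E$ is a subgroup;
\item every pointed map to $D$ with image in $H$ factors through $E$;
\item $E$ has coordinates in $W(H):=\{a\in W: v(a)\ge0\text{ on }H\cap D\}$.
\end{enumerate}
In particular, $\ell(E)$ is dual to $\{da(0):a\in W(H)\}$.
\end{lem}
\begin{proof}
Let $V_1$ be an affine open on which $x$ cuts out the zero section. Let $\mc M$ be the $R$-scheme of square matrices of size $gp$. Consider the scheme $\mc H$ of triples
$$(b,z,\mu)\in\phi^{-1}(V_1^p)\times\mathbb A^{gp}\times\mc M\quad\text{with}\quad x(\phi(b))=\mu z .$$
Over $\mc M^\circ:=\mathrm{GL}_{gp,K}$ it is a constant family with smooth fiber.

Apply flattening \cite{RG} and the reduced fiber theorem \cite[Thm. 2.1$'$]{BLR}. We obtain a morphism $\mc M'\to\mc M$, composed of blow-ups away from $\mc M^\circ$ and flat quasi-finite surjections. We also obtain a finite morphism $\mc H'\to\mc H\times_{\mc M}\mc M'$, which is an isomorphism over $\mc M^\circ$, such that $\mc H'\to\mc M'$ is flat with geometrically reduced fibers.

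Choose an affine open neighborhood $V\subset\phi^{-1}(V_1^p)$ of the zero section, and a finite affine cover of $\mc M'$. Over each member of the cover, the part of $\mc H'$ above $V$ is affine of finite type. Choose finitely many generators of its ring. Their specializations at all $\Kb$-points over $\mc M^\circ$ span a finite-dimensional subspace of $\mc O(V_{\Kb})$. Let $W$ be its image under $a\mapsto a-a(0)$.

A basis of $N$ is an $\Rb$-point of $\mc M$, and it lifts to $\mc M'$. The corresponding fiber $Y$ of $\mc H'$ is flat with reduced special fiber, and $Y(\Rb)=H$. The $\pi$-adic completion $\widehat Y$ is affine over $\widehat B$. Since its special fiber is reduced, its ring over an affine open of $\widehat B$ consists of all power-bounded analytic functions on the corresponding part of $H$. Therefore translations by $H$ act on $\widehat Y$. They are transitive on $Y(\kb)$, so $Y$ is smooth along its special fiber.

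Let $E$ be the residue class of the origin in $Y$. It is a polydisc. It is also the stabilizer in $H$ of a point of $Y(\kb)$, which gives (1). The ring of $Y$ over $V$ is generated by elements of $W(H)$, which gives (3). Under a pointed map as in (2), these generators pull back to integral power series without constant term. This gives (2).
\end{proof}

\subsection{The largest small polydisc}
\begin{defn}
For $r\in[0,1]$, a polydisc $E$ is \textbf{$r$-small} if $f(E)\subset E(r)$. Equivalently, $f$ is given in coordinates on $E$ by power series divisible by $t^r$.
\end{defn}

The largest $0$-small polydisc is $E_0:=D$.

\begin{prop}\label{prop2.1}
For $0<r\le1$ there is a largest $r$-small polydisc $E_r$. It is the polydisc attached by Lemma \ref{lem2.1} to the subgroup $H_r:=f^{-1}(E_r(r))$ of $B(\Rb)$. The family $(H_r)_r$ is definable.
\end{prop}
\begin{proof}
Step 1: three auxiliary groups. Put
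\begin{align*}
C_0&:=\{b\in B(\Rb): f^jb\in D(jr)\text{ for }1\le j<p\},\\
C_i&:=\{b\in D: f^jb\in D((i+j)r)\text{ for }0\le j<p\}\qquad(i=1,2),\\
M&:=\{\xi\in\Kb^g: f'^j\xi\in t^{(j+1)r}\Rb^g\text{ for }0\le j<p\}.
\end{align*}
Since $f^j$ is linear modulo degree $p$, we have $C_1=M$ and $C_2=t^rM$ as subsets of $\mb^g$.

We claim that $f(C_1)\subset C_2$. For $b\in C_1$, only the condition on $f^pb$ needs proof. The relation $(1+f)^p=1$ expresses $f^pb$ as $p$ times an element of $D(2r)$. Hence
$$v(f^pb)\ge\min(p-1+2r,\,2pr)\ge(p+1)r,$$
as required.

Step 2: linearization. Let $E\subset C_0$ be a polydisc, parametrized by a pointed map $\gamma$. For $j<p$ the series $t^{-jr}f^j\gamma$ is integral. Therefore $\ell(E)\subset t^{-r}M$, and
\begin{equation}\label{eq2.1}
f^j\gamma(y)\equiv f'^j\gamma'(0)y\pmod{t^{(j+2)r}}\qquad(y\in t^r\Rb^g,\ 0\le j<p).
\end{equation}
For a lattice $\Lambda$ with $M\subset\Lambda\subset t^{-r}M$, let $Q(\Lambda)$ be the set of $b\in D$ for which there is $\xi\in t^r\Lambda$ with
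$$f^jb\equiv f'^j\xi\pmod{t^{(j+2)r}}\qquad(0\le j<p).$$
Then $C_2\subset Q(\Lambda)\subset C_1$. Moreover $Q(\Lambda)$ is a subgroup, because the group law on $D((j+1)r)$ is addition modulo $t^{(j+2)r}$. By (\ref{eq2.1}),
\begin{equation}\label{eq2.2}
E(r)\subset Q(\Lambda)\ \text{ if }\ell(E)\subset\Lambda,\qquad E(r)+C_2=Q(\Lambda)\ \text{ if }\ell(E)=\Lambda .
\end{equation}

Step 3: the fixed point. The group $f^{-1}(Q(\Lambda))$ has the form considered in Lemma \ref{lem2.1}, and it lies between $C_1$ and $C_0$. Let $E_\Lambda$ be its polydisc, and put $\Phi(\Lambda):=\ell(E_\Lambda)$. The polydisc $\mb M\subset C_1$ is contained in $E_\Lambda$, so $M\subset\Phi(\Lambda)\subset t^{-r}M$. The map $\Phi$ is increasing. By the last assertion of Lemma \ref{lem2.1}, it is definable uniformly in $r$.

The lattices with $\Lambda\subset\Phi(\Lambda)$ form a non-empty definable family which is closed under sums. Their union is a definable submodule. By (D2), there is a smallest lattice $\Lambda_r$ containing it. Then $\Phi(\Lambda_r)$ contains the union, so $\Lambda_r\subset\Phi(\Lambda_r)$. Applying $\Phi$ shows that $\Phi(\Lambda_r)$ belongs to the family too. Hence $\Phi(\Lambda_r)=\Lambda_r$.

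Put $E_r:=E_{\Lambda_r}$. The group $E_r(r)$ contains $(\mb M)(r)=C_2$, so $E_r(r)=Q(\Lambda_r)$ by (\ref{eq2.2}). Thus $E_r$ is $r$-small and is attached to $H_r$. The construction is definable in $r$.

Finally let $E$ be any $r$-small polydisc. Then $f^j(E)\subset E(jr)$, so $E\subset C_0$. For $\Lambda:=\ell(E)+M$, (\ref{eq2.2}) gives $f(E)\subset Q(\Lambda)$, whence $E\subset E_\Lambda$. It follows that $\Lambda\subset\Phi(\Lambda)$. So $\Lambda\subset\Lambda_r$ and $E\subset E_r$.
\end{proof}

\subsection{Variation with the level}
The polydiscs $E_r$ decrease as $r$ grows.

\begin{defn}
An interval $[r,r+\epsilon]\subset[0,1]$ with $\epsilon>0$ is \textbf{linear} if there are coordinates $y_1,\dots,y_g\in W$ on $E_r$ and rational \textbf{weights} $w_i\ge0$ such that
$$E_{r+\eta}=\{b\in E_r: v(y_i(b))>w_i\eta\text{ for all }i\}\qquad(0\le\eta\le\epsilon).$$
\end{defn}

Subintervals of a linear interval are linear, after rescaling the coordinates.

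\begin{thm}\label{thm2.1}
The interval $[0,1]$ is a finite union of linear intervals.
\end{thm}
\begin{proof}
The module $W(H_r)$ is definable, bounded, and spans $W$. It contains $a$ as soon as it contains $\mb a$. So it is a lattice by (D2).

By (D3) and (D1), outside finitely many points $[0,1]$ is a finite union of intervals $(r_1,r_2)$ of the following kind. There are a basis $(a_i)$ of $W$ and affine functions $\alpha_i$ such that the elements $t^{-\alpha_i(r)}a_i$ form a basis of $W(H_r)$, and the differentials of the first $g$ of them form a basis of the dual of $\ell(E_r)$. These $g$ functions are then coordinates on $E_r$. Their slopes $w_i$ are non-negative. It remains to examine the endpoints.

The union $E'$ of the $E_r$ with $r>r_1$ is a polydisc with coordinates $t^{-\alpha_i(r_1)}a_i$, and $E'\subset E_{r_1}$. The eigenvalues of $t^{-r_1}f'$ have valuation at least $1-r_1$. Choose coordinates $z$ on $E_{r_1}$ in which the $i$-th component of $f'$ involves only the $z_j$ with $j\ge i$. For $0<\eta\le1-r_1$, consider the polydisc
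$$v(z_i)>(g+i)\eta\qquad(1\le i\le g).$$
On it, every term of the $i$-th component of $t^{-r_1}f$ has valuation greater than $(g+i+1)\eta$. So this polydisc is $(r_1+\eta)$-small, and it lies in $E'$. Letting $\eta$ tend to $0$ gives $E'=E_{r_1}$.

Let $E''\subset E'$ be defined by $v(a_i)>\alpha_i(r_2)$. Smallness is expressed by closed inequalities on the coefficients of $f$, so $E''$ is $r_2$-small. Hence $E''\subset E_{r_2}$. On the other hand $\ell(E_{r_2})\subset\bigcap_{r<r_2}\ell(E_r)=\ell(E'')$. So $E''=E_{r_2}$.
\end{proof}

\begin{ex}
Let $p=2$ and $\sigma_0=-1$, and let $B$ be an elliptic curve with supersingular reduction. If $a$ is the coefficient of $x^2$ in $f$, then $E_r$ is the disc $v(x)>\max(r/3,\,r-v(a))$. The weight changes inside $[0,1]$ exactly when $v(a)<2/3$, which is the classical condition for a canonical subgroup.
\end{ex}

The groups $Q_r:=E_r(r)$ decrease, and $Q_0=D$. For $b\in D$ put
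$$\psi(b):=\max\{r\in[0,1]:b\in Q_r\}.$$
On a linear interval $[r,r+\epsilon]$ we have
\begin{equation}\label{eq2.3}
\min(\psi(b)-r,\epsilon)=\min\Big(\epsilon,\ \min_i\frac{v(t^{-r}y_i(b))}{w_i+1}\Big)\qquad(b\in Q_r).
\end{equation}
This shows that the maximum exists. It also shows, for $r<1$, that $\psi(b)>r$ if and only if $b\in E_r(a)$ for some $a>r$.

\begin{lem}\label{lem2.2}
Let $[r,r+\epsilon]$ be linear. For $y\in E_r$ put
$$\nu(y):=\min\big(\epsilon,\ \min_{w_i>0}v(y_i)/w_i\big).$$
\begin{enumerate}[(1)]
\item We have $\min(\psi(fy)-r,\epsilon)=\nu(y)$.
\item If $\psi(c)>r$, then $y\mapsto\min(\psi(c+fy)-r,\epsilon)$ attains its maximum on $E_r$.
\end{enumerate}
\end{lem}
\begin{proof}
The sets $\{\nu\ge\eta\}=\bigcap_{\eta'<\eta}E_{r+\eta'}$ are subgroups. So all the functions considered are invariant under translation by $E_{r+\epsilon}$. By the inverse function theorem, every element of $E_r$ is the sum of an element whose coordinates of weight $0$ vanish and an element whose other coordinates vanish. The latter lies in $E_{r+\epsilon}$. We may therefore assume that $y_i=0$ whenever $w_i=0$.

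(1) The inequality $\ge$ holds because each $E_{r+\eta}$ is $(r+\eta)$-small. Suppose that $\eta:=\nu(y)<\epsilon$ and $\psi(fy)>r+\eta$. Write the $i$-th component of $t^{-r}f$ as $h_i=\sum_\alpha c_\alpha y^\alpha$. Smallness gives
$$v(c_\alpha)+\eta'\,w\cdot\alpha\ge(w_i+1)\eta'\qquad(0\le\eta'\le\epsilon).$$
As $0<\eta<\epsilon$, equality at $\eta'=\eta$ forces $w\cdot\alpha=w_i+1$.

Choose $d>0$ with all $dw_i\in\Z$, and consider the pointed map $\gamma(s):=(s^{dw_i}y_i)_i$. In the series $h_i(\gamma(s))$, all terms of valuation exactly $(w_i+1)\eta$ have the same degree in $s$. Their sum has larger valuation, since $v(h_i(y))>(w_i+1)\eta$. So every coefficient of the series has valuation greater than $(w_i+1)\eta$.

The coefficients lie in a discretely valued field. Hence $f\gamma$ has image in $Q_{r+\eta''}$ for some $\eta''\in(\eta,\epsilon]$. By Lemma \ref{lem2.1} (2), $\gamma$ factors through $E_{r+\eta''}$. This is absurd, because $\nu(\gamma(s))$ tends to $\eta$ as $v(s)$ tends to $0$.

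(2) By (1), it is enough to consider those $y$ with $\nu(y)\ge\min(\psi(c)-r,\epsilon)$. They form a closed polydisc. By (\ref{eq2.3}), our function is there the minimum of $\epsilon$ and finitely many positive multiples of valuations of analytic functions. On the rational subdomain where one of these functions gives the minimum, it is invertible. Apply the maximum principle to its inverse.
\end{proof}

\section{Making the fixed ideal invertible}\label{sec3}
Let $A$ and $G$ be as in Theorem \ref{thm1.1}, and let $\sigma$ generate the normal subgroup of order $p$. Enlarge $K$ so that $\zeta\in K$ and $A$ has split semi-abelian reduction. We apply Section \ref{sec2} to the identity component $B$ of the N\'eron model and the linear part $\sigma_0$ of $\sigma$. For $z\in A(\Kb)$ put
$$\delta(z):=\sigma z-z,\qquad\rho(z):=\begin{cases}\psi(\delta(z))&\text{if }\delta(z)\in D,\\0&\text{otherwise.}\end{cases}$$

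The function $\rho$ is $G$-invariant. Indeed, $E_r$ and $Q_r$ are $\sigma_0$-stable subgroups, and $\sigma^iz-z=(1+\sigma_0+\dots+\sigma_0^{i-1})\delta(z)$. So $E_r$, $Q_r$ and $\rho$ do not depend on the choice of the generator $\sigma$.

We work over bases of the form
\begin{equation}\label{eq3.1}
\Sigma=\Spec R[s_1,\dots,s_l,e_1,e_1',\dots,e_n,e_n']/(s_1\cdots s_l-\tau_0,\ e_je_j'-\tau_j),
\end{equation}
where the $\tau_j\in R$ are non-zero non-units. With its special fiber as boundary, $\Sigma$ is log smooth and saturated over $S$. Let $T$ be the torus of its diagonal automorphisms.

\begin{defn}\label{defn3.1}
A \textbf{presentation of level $r\in[0,1]$} is a smooth scheme $X$ over some $\Sigma$, with commuting actions of $G$ and $T$, which satisfies the conditions below. The morphism $X\to\Sigma$ is required to be $G$-invariant and $T$-equivariant.
\begin{enumerate}[(1)]
\item We have $X_K=A\times\Sigma_K$ equivariantly. The torus acts with finite stabilizers, and there is an affine geometric quotient morphism $X\to X/T$ with $X/T$ projective over $R$.
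\item The fixed ideal of $\sigma$ is $\theta J$, where $J$ is an ideal and $\theta$ is a monomial in the $e_j$ with $v(\theta)=\min(\rho,r)$. At an $\Rb$-point, $v(J)>0$ implies $\rho\ge r$. If $r<1$, then $v(J)>0$ is equivalent to $\rho>r$.
\item Let $r<1$, and let $x\in X(\kb)$ be a zero of $J$, with image $s$ in $\Sigma$. After enlarging $K$ we have $\widehat{\mc O}_{X,x}=\widehat{\mc O}_{\Sigma,s}[[y_1,\dots,y_g]]$, where the $y_i$ are viewed as coordinates on $E_r$. There is $c\in Q_r$ such that, in the group $E_r$,
$$\delta=c+f(y),\qquad\sigma(y)=y+\delta .$$
\end{enumerate}
\end{defn}

A presentation remains one when $K$ is enlarged.

\subsection{Mumford models}
\begin{lem}\label{lem3.1}
After enlarging $K$, there is a presentation $X$ of level $0$. Near the zeros of $J$, the map $\delta$ comes from a morphism of $\pi$-adic formal schemes with target $\widehat B$.
\end{lem}
\begin{proof}
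Write $A^{\mathrm{an}}=\widetilde B_K^{\mathrm{an}}/\Pi$, where $\widetilde B$ is the Raynaud extension and $\Pi$ is the group of periods. Let $N$ be the cocharacter group of the torus of $\widetilde B$. The homomorphism $\trop:\widetilde B(\Kb)\to N_\Q$ has kernel $B(\Rb)$, and we normalize it by $\trop(n(\pi))=n$. The lifts to $\widetilde B_K$ of the elements of $G$ form an extension $\Gamma$ of $G$ by $\Pi$. It acts on $N_{\mathbb R}$ by integral affine maps.

Every $\Pi$-periodic rational polytopal decomposition of $N_{\mathbb R}$ defines a formal model of $A$, and some of these models are projective; see \cite{Ku} and \cite[\S4]{Gu}. Start from a projective one. Pass to the common refinement of its $\Gamma$-translates, whose model is finite over a product of projective models, and then to the barycentric subdivision. Now each simplex embeds in the quotient complex by $\Gamma$.

As in \cite[\S4]{Ku}, apply the subdivision theorem \cite[Ch. III]{KKMS} to the quotient complex and enlarge $K$. We get a $\Gamma$-invariant unimodular triangulation with vertices in $N$, such that the vertices of any simplex lie in distinct orbits. Its model $P$ is projective and strictly semistable, and $G$ acts on it.

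Let $P_1,\dots,P_l$ be the sums of the $G$-orbits of components of $P_k$. They are smooth divisors. Let $X\to P$ be the torus torsor of equations $s_i$ of the $P_i$ with $s_1\cdots s_l=\pi$. It is smooth over $\Sigma=\Spec R[s]/(s_1\cdots s_l-\pi)$ and satisfies (1).

Suppose that an $\Rb$-point of $X$ has $\sigma$-fixed reduction, or has $\delta\in D$. Let $\Delta$ be the simplex whose relative interior contains the tropicalization of a lift of this point. In both cases a lift $\widetilde\sigma\in\Gamma$ preserves $\Delta$, hence fixes its vertices. Call them $n_1,\dots,n_j$, numbered so that $n_i$ belongs to $P_i$.

Let $\mf S\subset\widehat\Sigma$ be the open where $s_{j+1},\dots,s_l$ are invertible, and put
$$\kappa(s):=n_1(\pi)+\sum_{i=2}^j(n_i-n_1)(s_i)\in\widetilde B_K .$$
By the toric description of the chart of $\Delta$, the map $(b,s)\mapsto(b+\kappa(s),s)$ identifies $\widehat B\times\mf S$ with the part of $\widehat X$ over this chart. Since $\sigma_0$ fixes the cocharacters $n_i-n_1$, the difference $c_0:=\widetilde\sigma\kappa(s)-\kappa(s)$ is a constant in $B(R)$. In this chart we therefore have
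$$\delta=c_0+f(b),\qquad\sigma(b,s)=(b+\delta,s).$$
This gives (2) with $\theta=1$, and the last assertion. Translating $b$ gives (3).
\end{proof}

\subsection{Raising the level}
\begin{prop}\label{prop3.1}
After enlarging $K$, there is a presentation of level $1$.
\end{prop}
\begin{proof}
We start from Lemma \ref{lem3.1}. By Theorem \ref{thm2.1}, it suffices to pass from level $r$ to level $r+\epsilon$ along a linear interval, with coordinates $y_i$ and weights $w_i$. Put
$$\varphi:=\min(\max(\rho-r,0),\epsilon).$$
It is positive exactly on the residue classes of the zeros $x\in X(\kb)$ of $J$. On such a class it attains a maximum $\epsilon(x)$, by Lemma \ref{lem2.2} (2). Translate $y$ in Definition \ref{defn3.1} (3) so that the maximum is attained at $y=0$. Since the $Q_{r'}$ are groups, Lemma \ref{lem2.2} (1) gives
\begin{equation}\label{eq3.2}
\varphi=\min(\nu(y),\epsilon(x)).
\end{equation}
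In Steps 1--3 we assume that $\epsilon(x)=\epsilon$ for all $x$.

Step 1: the blow-up. On the $\pi$-adic completion of $X$, the functions $h_i:=t^{-r}y_i(\delta)$ are regular near the zeros of $J$. For $r=0$ this follows from Lemma \ref{lem3.1}. For $r>0$, these zeros lie in the open where $t^r/\theta$ is a unit. There $\delta\in Q_r$, so the $h_i$ are analytic and bounded by $1$, and $X$ is normal. In both cases, (\ref{eq2.3}) shows that near the zeros of $J$
$$\varphi=\min\big(\epsilon,\ \min_iv(h_i)/(w_i+1)\big).$$

Choose an integer $d>0$ with all $dw_i\in\Z$, and put $\tau:=t^{\epsilon/d}$. Enlarge $K$ so that $\tau$ and the $y_i$ are defined over it. For $n\in\Z$, let $\mf a_n\subset\mc O_X$ be the ideal of functions $a$ with $v(a)\ge n\varphi/d$ at all $\Rb$-points. Put
$$X^\sharp:=\Spec_X\bigoplus_{n\in\Z}\mf a_ne^{-n},\qquad e':=\tau e^{-1}.$$
By the valuative criterion, this algebra is locally the integral closure of
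$$\mc O[e,\ \tau e^{-1},\ h_ie^{-d(w_i+1)}]$$
in $\mc O[e^{\pm1}]$. So it is of finite type. Away from the zeros of $J$, it is $\mc O[e^{\pm1}]$.

By the reduced fiber theorem we may enlarge $K$ so that $X^\sharp$ has reduced special fiber. Its base changes to further extensions are then normal, so its formation commutes with them. As $\varphi$ is invariant, $G\times T$ acts on $X^\sharp$ fixing $e$. The grading gives an action of $\Gm$.

Let $\Sigma':=\Sigma[e,e']/(ee'-\tau)$. At a zero $x$ of $J$ we have $\varphi=\nu(y)$. Hence the base change of $X^\sharp$ to $\widehat{\mc O}_{X,x}$ is the normalization of the spectrum of
\begin{equation}\label{eq3.3}
\widehat{\mc O}_{X,x}[e,e',y_1',\dots,y_g']/(ee'-\tau,\ e^{dw_i}y_i'-y_i).
\end{equation}
This ring is the base change of the polynomial algebra $\mc O_{\Sigma'}[y']$ along the regular homomorphism $\mc O_\Sigma[y]\to\widehat{\mc O}_{X,x}$. So it is already normal, and $X^\sharp$ is smooth over $\Sigma'$.

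Let $X'\subset X^\sharp$ be the complement of the common zeros of the $\mf a_ne^{-n}$ with $n>0$. Then $X'/\Gm=\Proj_X\bigoplus_{n\ge0}\mf a_n$. The stabilizers of $T$ are finite, so a power of $\mc O(1)$ descends, and this scheme has a geometric quotient by $T$ which is projective over $X/T$. Thus $X'$ satisfies (1). At every $\Rb$-point of $X'$ we have $d\,v(e)=\varphi$. So $\theta':=\theta e^d$ has valuation $\min(\rho,r+\epsilon)$.

Step 2: the fixed ideal $I'$ of $X'$. Away from the zeros of $J$ we have $X'=X\times\Gm$ and $I'=(\theta')$. Consider an $\Rb$-point of $X'$ over the residue class of a zero $x$, and put $\eta:=\varphi>0$. Its component $y$ lies in the group $\{\nu\ge\eta\}$.

In the coordinates $y_i'=y_i/e^{dw_i}$, this group is a product of open and closed unit discs. Translations and their inverses are given by integral power series, so they preserve distances. From (\ref{eq3.3}) we get
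$$v(I')=\min_iv\big(y_i'(y+\delta)-y_i'(y)\big)=\min_iv(y_i'(\delta)).$$
The $y_i'$ are coordinates on $E_{r+\eta}$, and $\delta\in Q_{r+\eta}$. Hence $v(I')\ge r+\eta=v(\theta')$. When $r+\eta<1$, the remark after (\ref{eq2.3}) shows that the inequality is strict if and only if $\rho>r+\eta$. That can only happen for $\eta=\epsilon$. Since $X'$ is normal, $I'=\theta'J'$ for an ideal $J'$, and (2) holds.

Step 3: the local form. At a zero of $J'$ we have $\eta=\epsilon$, so $e'$ is a unit. By (\ref{eq3.3}), the residue class of this zero is the product of a residue class of $\Sigma'$ and a coset $b+E_{r+\epsilon}$. Translating by $b$ gives (3).

Step 4: the general case. The function $x\mapsto\epsilon(x)$ is definable, so it takes finitely many values by (D1). Apply Steps 1--3 to $[r,r+\epsilon_1]$, where $\epsilon_1$ is the least value.

By (\ref{eq3.2}), the locus $\rho>r+\epsilon_1$ in the residue class of $x$ is empty if $\epsilon(x)=\epsilon_1<\epsilon$. If $\epsilon(x)>\epsilon_1$, it is given by $y\in E_{r+\epsilon_1}$. So the maxima of $\varphi$ on the residue classes of the zeros of $J'$ are among the remaining values $\epsilon(x)$. After finitely many repetitions we reach level $r+\epsilon$.
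\end{proof}

\subsection{The horizontal fixed locus}
\begin{prop}\label{prop3.2}
Let $X$ be a presentation of level $1$. Let $X'$ be the complement of the zeros of $Je^{-1}$ in $\Spec_X\mc O_X[e,Je^{-1}]$. Then $X'$ is smooth over $\Sigma\times\mathbb A^1$, and the fixed ideal of $\sigma$ on $X'$ is $(\theta)$. The quotient of $X'$ by $T\times\Gm$ is projective, and its generic fiber is the blow-up of $A$ along $A^\sigma$.
\end{prop}
\begin{proof}
The zeros of $J$ lie in the open $U$ where $t/\theta$ is a unit. Let $\Spec C\subset U$ be a $\sigma$-stable affine open. The operator $(\sigma-1)/t$ preserves $C$. It is killed by the monic polynomial with roots $(\zeta^i-1)/(\zeta-1)$, $0\le i<p$, and these roots are distinct in $k$. Therefore $C=\bigoplus_{i\in\Z/p\Z}C_i$, where $\sigma$ acts on $C_i$ by $\zeta^i$.

So $\mu_p$ acts on $U$ over $\Sigma$, and $J$ is generated by the $C_i$ with $i\ne0$. Thus $J$ defines the fixed scheme of $\mu_p$. This scheme is smooth over $\Sigma$, because $\mu_p$ is linearly reductive. Hence $X'$, an open part of the deformation to its normal cone, is smooth over $\Sigma\times\mathbb A^1$.

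The action of $\mu_p$ lifts to $X'|_U$ with $e$ in degree $0$. There the elements of non-zero degree generate the unit ideal, so the fixed ideal of $\sigma$ is $(t)=(\theta)$. Away from the zeros of $J$ we have $X'=X\times\Gm$. Finally, $X'/\Gm$ is the blow-up of $J$.
\end{proof}

\section{Semistable models of quotients}\label{sec4}
\subsection{Quotients of log regular schemes}
\begin{lem}\label{lem4.1}
Let $X$ be a log regular scheme with Zariski charts, quasi-projective over a complete discrete valuation ring. Let $\sigma$ be an automorphism of $X$ of prime order preserving the boundary. Assume that the fixed ideal is invertible, and that each $\overline M_x^{\mathrm{gp}}$ is generated by $\sigma$-invariant rational functions. Then $X\to X/\sigma$ is finite flat, and $X/\sigma$ is log regular with the same charts.
\end{lem}
\begin{proof}
If an automorphism of prime order of a normal local ring has principal fixed ideal, the ring is free over its invariants \cite[Thm. 2]{KL}. This gives flatness.

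Split $M^{\mathrm{gp}}_x\to\overline M^{\mathrm{gp}}_x$ by invariant functions. We get a chart at $x$ which descends to the image $y$ of $x$. Let $\mf i\subset\mc O_y$ be the ideal generated by its non-units. Then $\mc O_y/\mf i\to\mc O_x/\mf i\mc O_x$ is flat and local, with regular target. So $\mc O_y/\mf i$ is regular. The dimension condition in the definition of log regularity is the same at $x$ and at $y$.
\end{proof}

The next lemma is a form of the standard criterion for log smoothness over $S$.

\begin{lem}\label{lem4.2}
Let $Y$ be a log regular scheme of finite type over $R$ whose boundary contains the special fiber, and let $y$ be a closed point of $Y_k$. Then $Y$ is log smooth at $y$ in each of the following cases.
\begin{enumerate}[(1)]
\item A component of $Y_k$ through $y$ has multiplicity one.
\item The point $y$ is in the image of a morphism of log schemes $Y'\to Y$ over $S$, with $Y'$ log smooth.
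\end{enumerate}
\end{lem}
\begin{proof}
We may assume that $k=\kb$. Choose a chart $Q\cong\overline M_y$, and write $\pi=uq$ with $u$ a unit and $q\in Q$. Let $\mf i$ be the ideal generated by $Q\setminus\{1\}$. The group
$$\Omega_y:=\big(M_y^{\mathrm{gp}}/(1+\mf m_y^2+\mf i)\big)\otimes\Z/p\Z\ \cong\ (Q^{\mathrm{gp}}\otimes\Z/p\Z)\oplus\mf m_y/(\mf m_y^2+\mf i)$$
is functorial in $(Y,y)$. It suffices to show that $Y$ is log smooth at $y$ if and only if the class of $\pi$ in $\Omega_y$ is non-trivial.

If $q$ is not a $p$-th power in $Q^{\mathrm{gp}}$, we can absorb $u$ in the chart \'etale locally. Then $Y$ is smooth over $R[Q]/(q-\pi)$. If $du\ne0$ on the stratum at $y$, then $Y$ is smooth over $R[Q,u^{\pm1}]/(uq-\pi)$. Both assertions follow from the structure of the completed local ring \cite[Thm. 3.2]{Ka2}, and both targets are log smooth.

Conversely, a log smooth $Y$ is \'etale locally smooth over some $R[Q']/(q'-\pi)$, where $q'$ is not a $p$-th power in $Q'^{\mathrm{gp}}$ \cite[Thm. 3.5]{Ka1}. Suppose that $q'$ becomes a $p$-th power in $\overline M_y^{\mathrm{gp}}$. Up to a $p$-th power it is then a character of the torus stratum which is not a $p$-th power. Such a character has non-zero differential.
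\end{proof}

\begin{lem}\label{lem4.3}
Let $Y$ be a log regular scheme of finite type over a complete discrete valuation ring. Let a split torus $T$ act on $Y$ generically freely, with finite stabilizers and with an affine geometric quotient morphism $Y\to Y/T$. Assume that $Y$ has Zariski charts consisting of semi-invariant functions. For a character $\chi$, let $\mf t_\chi$ be the ideal generated by the functions of weight $\chi$.
\begin{enumerate}[(1)]
\item There is a finite product $\mf t$ of ideals $\mf t_\chi$ whose normalized blow-up $Y'$ has a log regular quotient $Y'/T$, projective over $Y/T$. Its boundary comes from the boundary of $Y$ and the zeros of $\mf t$.
\item If $Y$ is log smooth over $S$ with reduced special fiber, then $Y'/T$ is log smooth over $S$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is the torification theorem of Abramovich and Temkin, together with their result that quotients of toroidal actions are log regular \cite[Thms. 4.6.5 and 3.3.12]{AT}.

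For (2), the generic fiber is log regular of characteristic $0$, hence log smooth. Let $y$ be a closed point of $Y_k$. Its orbit is closed and smooth. Choose semi-invariant functions which form a regular system of equations for the orbit inside its stratum, and add their zeros to the boundary near $y$. The new log structure is log regular, and it is log smooth by Lemma \ref{lem4.2} (1).

The ideal of the orbit is now generated by semi-invariant monomials. Expanding semi-invariant functions in these monomials, and using Krull's intersection the\-o\-rem, we see that each $\mf t_\chi$ is a monomial ideal near $y$. So $Y'$ is a log blow-up for the new structure over a neighborhood of $y$, and is therefore log smooth. It maps to $Y'/T$ as a log scheme. We conclude by Lemma \ref{lem4.2} (2).
\end{proof}

The ideals $\mf t_\chi$ are trivial where $T$ acts freely. They are preserved by every automorphism which commutes with $T$.

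\subsection{Proofs of Theorems \ref{thm1.1} and \ref{thm1.2}}\label{subsec4.2}
\begin{proof}[Proof of Theorem \ref{thm1.1}]
Take $X'$ from Propositions \ref{prop3.1} and \ref{prop3.2}, and write $T$ for its full torus. As boundary take the union of the special fiber and the divisor $e=0$. Then $X'$ is log smooth with reduced special fiber, its charts are $G$-invariant, and the fixed ideal of $\sigma$ is invertible.

By Lemmas \ref{lem4.1} and \ref{lem4.2}, the scheme $Y:=X'/\sigma$ is log smooth with reduced special fiber. The torus acts on it with finite stabilizers and with projective quotient $(X'/T)/\sigma$. Lemma \ref{lem4.3} gives a projective log smooth scheme $Y_1$ with an action of $G/\langle\sigma\rangle$. Its generic fiber maps birationally to $A/\sigma$.

The group $G/\langle\sigma\rangle$ has order prime to $p$. By Gabber's modification theorem \cite[Exp. VIII, Thm. 5.6.1, and Exp. X, Thm. 1.1]{IT}, an equivariant projective modification of $Y_1$ has a log smooth quotient $Y_2$. This modification is an isomorphism where the action is free and the log structure is trivial. If $G=\langle\sigma\rangle$, we take $Y_2=Y_1$.

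By \cite{Ni}, a log blow-up $Y_3$ of $Y_2$ is regular and has a boundary with strict normal crossings. Remove the horizontal components from the boundary. The result is log regular, and it is log smooth by Lemma \ref{lem4.2} (2). Its boundary is now the special fiber. After enlarging $K$, a log blow-up of its saturated base change is strictly semistable; see \cite[Ch. IV]{KKMS} and \cite{Sa}. This is $\mc Y$.

None of these operations changes the generic fiber over the locus where $G$ acts freely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.2}]
Let $p=2$ and $G=\{\pm1\}$, and follow the preceding proof. The generic fiber of $Y/T$ is $\Km(A)$. On $Y_K$ the stabilizers of $T$ are trivial, except along $e=0$. There they are $\mu_2$, which acts by $-1$ on $e$ and trivially on the divisor.

So on $Y_K$ each $\mf t_\chi$ is $(1)$ or $(e)$, and its blow-up is trivial. Hence $(Y_1)_K=\Km(A)$, and its boundary is a smooth divisor. Log blow-ups do not alter such a pair. Therefore $\mc Y_K=\Km(A)$.

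If $p$ is odd, construct $X$ for $G=\{\pm1\}$ as in the first part of the proof of Lemma \ref{lem3.1}. The involution is already an action of $\mu_2$. So the proof of Proposition \ref{prop3.2} applies with $\theta=1$, and we conclude in the same way.
\end{proof}

\begin{ex}
Let $p=3$, and let $A_0$ be an abelian surface. The symmetric group on three letters acts on the kernel of the sum map $A_0^3\to A_0$, and it satisfies the hypothesis of Theorem \ref{thm1.1}. So the generalized Kummer fourfold of $A_0$ is birational, over a finite extension, to a variety with strictly semistable reduction.
\end{ex}

\section{Regular models of wild twists}\label{sec5}
\begin{proof}[Proof of Theorem \ref{thm1.3}]
Let $K_0$ be a field over which there is a presentation $X\to\Sigma$ of level $1$ for $G=\langle\sigma\rangle$. To simplify the notation, assume that $K_0=K$. We also write $\sigma$ for the chosen generator of $\mathrm{Gal}(L/F)$.

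Let $\pi_L$ be a uniformizer of $L$. Put
$$\Theta:=\Spec\mc O_L[u^{\pm1}],\qquad s:=\pi_L/u,$$
and extend $\sigma$ to $\Theta$ by $\sigma s=s$. The fixed ideal of $\Theta$ is generated by the elements $\sigma b/b-1$ with $b\in L^\times$. So it equals $(s^m)$ for some $m\ge0$. By Kummer theory, it contains $t=\zeta-1$.

Since $X$ is log smooth and saturated over $S$, the scheme $X\times_R\Theta$ is log regular, with the special fiber as boundary. Its log structure is generated by $s$ and the coordinates of $\Sigma$. These are invariant under the diagonal action of $\sigma$.

The fixed ideal of this action is $\theta J+(s^m)$. At the zeros of $J$ we have $(\theta)=(t)\subset(s^m)$. Hence the fixed ideal is the monomial ideal $(\theta,s^m)$.

Let $Z$ be its log blow-up. The affine charts of $Z$ are obtained by adjoining monomials, and these are $\sigma$-invariant. So the fixed ideal of $Z$ is the pull-back of $(\theta,s^m)$, which is invertible. By Lemma \ref{lem4.1}, the scheme $Z/\sigma$ is log regular.

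Let $\Gm$ act by scaling $u$. Then $T\times\Gm$ acts on $Z/\sigma$ with finite stabilizers, and the quotient is projective over $\mc O_F$. On the generic fiber the action is free, with quotient $A^{L/F}$. By Lemma \ref{lem4.3} (1), the twist $A^{L/F}$ has a projective log regular model whose boundary is the special fiber. By \cite{Ni}, a log blow-up of this model is regular, and its reduced special fiber has strict normal crossings.
\end{proof}

\end{document}
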